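\documentclass[a4paper,12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\lar}{\longrightarrow}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}

\title{Sally modules and equations of projective varieties}
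\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{AMS 2020 {\em Mathematics Subject Classification}. Primary 14N05; Secondary 13A30, 13A35, 13D02, 14B05.}

\begin{abstract}
\noindent
Let $X$ be a nondegenerate projective variety of degree $e$ and codimension $c$ over an algebraically closed field of any characteristic. We prove that the hypersurfaces of degree at most $e-c+1$ containing $X$ intersect in $X$ as a set, and that they define $X$ as a scheme (i) at every smooth point, (ii) at every rational singularity in characteristic zero, and (iii) at every Cohen--Macaulay $F$-injective point in positive characteristic. The bound is sharp. This answers a question of Noma for all smooth varieties and for varieties with rational singularities. The equations come from a Cayley--Hamilton identity for the Sally module of the irrelevant ideal, after a change of rings.
\end{abstract}

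\maketitle

\section{Introduction}

\noindent
Let $k$ be an algebraically closed field and let $X\subset \PP^N$ be a nondegenerate variety, that is, an integral closed subscheme lying on no hyperplane. We write $n$ for its dimension, $e$ for its degree and $c=N-n\geq 1$ for its codimension. Let $\bT$ be the coordinate ring of $\PP^N$, let $\p$ be the ideal of $X$, and set $\bR=\bT/\p$. The ideal generated by the forms of $\p$ of degree at most $m$ is denoted by $\p_{\leq m}$. We say that $X$ is {\em defined in degree $m$ at} a closed point $\xi\in\PP^N$ if $\p_{\leq m}$ and $\p$ give the same ideal of $\cO_{\PP^N,\xi}$. For $\xi\notin X$ this means that some hypersurface of degree at most $m$ contains $X$ and misses $\xi$.

\medskip

The classical estimate for $m$ uses cones over $X$.

\begin{Theorem}\label{Mumford}{\rm (Mumford, \cite{Mum})}
The variety $X$ is defined in degree $e$ at every point of $\PP^N$ that is not a singular point of $X$.
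\end{Theorem}

The expected value is $e-c+1$. Indeed, the regularity conjecture of Eisenbud and Goto \cite{EG} asserts that $\p$ is $(e-c+1)$-regular. It holds for curves (\cite{GLP}), for smooth surfaces in characteristic zero (\cite{Laz}) and when $\bR$ is Cohen--Macaulay (\cite{EG}). McCullough and Peeva \cite{MP} disproved it for singular varieties. For smooth varieties it remains open; see \cite{KP} for general bounds, and \cite{CH} for the toric case.

\medskip

Noma \cite{Noma10} singled out the following consequence of the conjecture as a problem.
\begin{quote}
{\em Is $X$ the scheme-theoretic intersection of the hypersurfaces of degree at most $e-c+1$ that contain it?}
\end{quote}
His equations are cones whose vertices are spanned by general points of $X$. They settle the question away from the singular points of $X$ and the points from which $X$ is projected nonbirationally. By analyzing the latter points he later proved, for $X$ smooth in characteristic zero, that the twisted ideal sheaf $\cI_X(e-c+1)$ is semiample (\cite{Noma18}). To our knowledge these are the strongest general results on the question. At a point of multiplicity greater than one all such cones are singular, so equations of another kind are needed there.

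\medskip

Our main result is the following.

\medskip

\noindent{\bf Theorem \ref{main} }{\it Let $X\subset\PP^N$ be a nondegenerate variety of degree $e$ and codimension $c$, and let $\xi$ be a closed point of $\PP^N$. Then $X$ is defined in degree $e-c+1$ at $\xi$ in each of the following cases:
\begin{enumerate}
\item[{\rm (1)}] $\xi\notin X$, or $\xi$ is a smooth point of $X$.
\item[{\rm (2)}] $k$ has characteristic zero and $X$ has a rational singularity at $\xi$.
\item[{\rm (3)}] $k$ has positive characteristic and $\cO_{X,\xi}$ is Cohen--Macaulay and $F$-injective.
\end{enumerate}}

\medskip

\noindent
Thus the answer is affirmative for smooth varieties in every characteristic and for varieties with rational singularities. The degree cannot be lowered (Example~\ref{sharp}), and some condition on the singularities is necessary (Example~\ref{cone}).

\medskip

The number $e-c-1$ is the rank of a module. Let $\m$ be the irrelevant ideal of $\bR$, let $Q$ be a minimal reduction of $\m$ generated by linear forms, and consider the Sally module (\cite{V94})
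\[ S_Q(\m)=\bigoplus_{j\geq 1}\m^{j+1}/\m Q^j. \]
We adapt the method of Ghezzi, Goto, Hong and Vasconcelos \cite{GGHV}. They present the special fiber of a Sally module by an exact sequence (\cite[Proposition 3.5]{GGHV}), control the module by passing to a Cohen--Macaulay extension (\cite[Theorem 2.6]{GGHV}), and return with the Cayley--Hamilton theorem to bound reduction numbers (\cite[Theorem 4.3]{GGHV}). The use of determinants for such bounds goes back to Vasconcelos \cite{V96} and Rossi \cite{Rossi}. Here the Cohen--Macaulay extension is the graded absolute integral closure of Hochster and Huneke, and the determinant is used to generate $\p$ locally.

\medskip

In Section 2 we show that the special fiber of $S_Q(\m)$ is a direct summand of $\bR$ of rank $e-c-1$ over a Noether normalization (Proposition~\ref{split}). We then construct linear functionals of negative degree on $\bR$ with prescribed behavior on a finite linear section of $X$ (Theorem~\ref{functionals}). Section 3 turns any family of functionals into equations that generate $\p$ outside an explicit hypersurface (Theorem~\ref{equations}). In Section 4 we choose the functionals so that this hypersurface misses a given point, and we deduce the case of characteristic zero by reduction modulo $p$.

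\section{Sally modules and linear functionals}

\noindent
We call a choice of coordinates $\bT=k[x_0,\ldots,x_n,y_1,\ldots,y_c]$ {\em admissible} if $x_0,\ldots,x_n$ have no common zero on $X$. In that case $Q=(x_0,\ldots,x_n)\bR$ is a minimal reduction of $\m$, and $\bR$ is a finitely generated torsion-free module of rank $e$ over $\bA=k[x_0,\ldots,x_n]$. A {\em functional of degree $t$} is an $\bA$-linear map $\phi:\bR\to\bA$ with $\phi(\bR_i)\subset\bA_{i+t}$ for all $i$. Lengths are denoted by $\lambda$.

In this section the coordinates are admissible and $k$ has characteristic $p>0$. The special fiber of the Sally module,
\[ S=S_Q(\m)[-1]\otimes\bR/\m=\bigoplus_{j\geq 2}\bR_j/\bA_{j-1}\bR_1, \]
fits into the exact sequence of graded $\bA$-modules
\begin{equation}\label{sally}
\bA\oplus\bA[-1]^c\stackrel{\iota}{\lar}\bR\lar S\lar 0,
\end{equation}
where $\iota$ sends the standard basis to $1,y_1,\ldots,y_c$.

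\subsubsection*{A Cohen--Macaulay extension}
We use the following theorem, in which one can take $\bB=\bR^{+\mathrm{gr}}$.

\begin{Theorem}\label{HH}{\rm (\cite[Theorem 5.15]{HH92})}
There is an $\mathbb N$-graded domain $\bB$, containing $\bR$ as a graded subring and integral over it, on which every homogeneous system of parameters of $\bR$ is a regular sequence.
\end{Theorem}

The observation on linear forms in the next proof is related to Smith's degree bounds for tight closure in \cite{Smith1}.

\begin{Proposition}\label{split}
With $\bB$ as above, the following hold.
\begin{enumerate}
\item[{\rm (1)}] $\bB$ is a free $\bA$-module with a homogeneous basis containing $1,y_1,\ldots,y_c$. Every element of this basis other than $1$ has positive degree.
\item[{\rm (2)}] There are functionals $\theta_0,\theta_1,\ldots,\theta_c$, of degrees $0,-1,\ldots,-1$, dual to $1,y_1,\ldots,y_c$. Hence $\iota$ is a split injection, and $S\simeq\bigcap_i\ker\theta_i$ is torsion-free of rank $e-c-1$.
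\end{enumerate}
\end{Proposition}

\begin{proof}
Since $x_0,\ldots,x_n$ is regular on $\bB$, we have $\Tor_1^{\bA}(k,\bB)=0$. Nakayama's Lemma holds for graded modules that are bounded below, so homogeneous lifts of a homogeneous basis of $\bB/Q\bB$ form an $\bA$-basis of $\bB$. The ring $\bB_0$ is a domain integral over $k$, so $\bB_0=k$ and $(Q\bB)_1=\bA_1$. As $\p$ contains no nonzero linear form, the elements $1,y_1,\ldots,y_c$ are linearly independent in $\bB/Q\bB$. This gives (1). For (2), restrict the corresponding coordinate functions of $\bB$ to $\bR$.
\end{proof}

\subsubsection*{Functionals on a finite linear section}
Set
\[ \Gamma=X\cap\{x_1=\cdots=x_n=0\},\qquad \fo=(x_0-1,x_1,\ldots,x_n)\subset\bA,\qquad V=\bR/\fo\bR. \]
Since $x_0$ vanishes at no point of $\Gamma$, the algebra $V$ is the coordinate ring of the finite scheme $\Gamma$. A functional $\phi$ induces a $k$-linear map $\overline{\phi}:V\to k$. For $j\geq 0$ we define
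\[ H_j=\{\overline{\phi}\mid \phi \text{ is a functional of degree } -j\}\subset V^*,\qquad W_j=H_j^{\perp}\subset V. \]
Multiplication by $x_0$ shows that $H_{j+1}\subset H_j$, so $W_j\subset W_{j+1}$.

Recall that a Cohen--Macaulay local ring $\cO$ is {\em $F$-injective} if Frobenius acts injectively on its top local cohomology module. If $\q$ is a parameter ideal, then $\cO/\q$ embeds in that module. It follows that
\begin{equation}\label{Fclosed}
a^q\in\q^{[q]}\ \text{ for some power $q$ of $p$}\quad\Longrightarrow\quad a\in\q .
\end{equation}
Regular local rings are Cohen--Macaulay and $F$-injective, and so are the $F$-rational local rings of varieties (see \cite[Section 4]{HH94}).

The functionals of degree $-j$ are the sections of $\omega_X(n+1-j)$. Our way of producing them by Frobenius follows the work of Smith \cite{Smith2}, Keeler \cite{Keeler} and Schwede \cite{Schwede} on global generation of adjoint sheaves.

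\begin{Theorem}\label{functionals}
Suppose that the local rings of $X$ at the points of $\Gamma$ are Cohen--Macaulay and $F$-injective.
\begin{enumerate}
\item[{\rm (1)}] $W_0=0$ and $W_1=k\cdot 1$.
\item[{\rm (2)}] Let $\xi\in\Gamma$ be a point such that $x_1/x_0,\ldots,x_n/x_0$ generate a reduction of the maximal ideal of $\cO_{X,\xi}$. Let $\n$ be the maximal ideal of the local factor of $V$ at $\xi$, regarded as an ideal of $V$. Then $W_j\cap\n^j=0$ for all $j\geq 1$.
\end{enumerate}
\end{Theorem}

\begin{proof}
Let $\bA^{\circ}$ be the localization of $k[x_1,\ldots,x_n]$ at $(x_1,\ldots,x_n)$, viewed as an $\bA$-algebra by $x_0\mapsto 1$, and let $\q$ be its maximal ideal. Then $\bR^{\circ}=\bR\otimes_{\bA}\bA^{\circ}$ is the semilocal ring of $X$ at $\Gamma$, and $V=\bR^{\circ}/\q\bR^{\circ}$. By the Cohen--Macaulay hypothesis $\bR^{\circ}$ is free over $\bA^{\circ}$. A functional $\phi$ induces $\phi^{\circ}:\bR^{\circ}\to\bA^{\circ}$. Dehomogenization and localization commute with $\Hom$ for finitely generated graded modules, so finitely many of the $\phi^{\circ}$ generate $\Hom_{\bA^{\circ}}(\bR^{\circ},\bA^{\circ})$. Below, $q$ runs over the powers of $p$.

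\medskip

\noindent{\em Claim.} Let $j\geq 1$ and let $a\in\bR^{\circ}$ have image $\overline{a}\in W_j$. Suppose that $a^q\in\q^{\nu(q)}\bR^{\circ}$ for $q\gg0$, where $\nu(q)-(j-1)q\to\infty$. Then $\overline{a}=0$.

\medskip

Let $\phi$ be a functional of degree $t$. The monomials $x^{\alpha}=x_0^{\alpha_0}\cdots x_n^{\alpha_n}$ with $0\leq\alpha_i<q$ form a basis of $\bA$ over its subring of $q$-th powers. Hence we can write uniquely
\[ \phi(f^q)=\sum_{\alpha}\phi_{\alpha}(f)^q\,x^{\alpha},\qquad f\in\bR. \]
By uniqueness each $\phi_{\alpha}$ is $\bA$-linear. It is a functional of degree $(t-|\alpha|)/q$ if this number is an integer, and it is zero otherwise. The identity passes to $\bR^{\circ}$ and gives
\[ \phi^{\circ}(a^q)\equiv\sum_{\alpha}\overline{\phi_{\alpha}}(\overline{a})^q\,x_1^{\alpha_1}\cdots x_n^{\alpha_n}\pmod{\q^{[q]}}. \]
If $|\alpha|>(j-1)q+t$ and $\phi_\alpha\neq0$, then $\phi_{\alpha}$ has degree at most $-j$, so $\overline{\phi_{\alpha}}(\overline{a})=0$. The right-hand side is therefore a polynomial $P$ of degree at most $(j-1)q+t$. Since $\phi^{\circ}(a^q)\in\q^{\nu(q)}$, we have $P\in\q^{[q]}+\q^{\nu(q)}$. This is a monomial ideal and $\deg P<\nu(q)$ for $q\gg0$, so $P\in\q^{[q]}$. Thus $\phi^{\circ}(a^q)\in\q^{[q]}$ for $q\gg0$.

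Apply this to a finite set of generators of the dual of the free module $\bR^{\circ}$. We obtain $a^q\in\q^{[q]}\bR^{\circ}$ for $q\gg0$. Now (\ref{Fclosed}), used at each point of $\Gamma$, gives $a\in\q\bR^{\circ}$ and proves the Claim.

\medskip

\noindent (2) Let $J\subset\bR^{\circ}$ be the inverse image of $\n$. It localizes to the maximal ideal at $\xi$ and agrees with $\q\bR^{\circ}$ at the other points of $\Gamma$. So $\q\bR^{\circ}$ is a reduction of $J$, and there is an $r$ with $J^{i+r}\subset\q^i\bR^{\circ}$ for all $i\geq0$. An element of $\n^j$ lifts to some $a\in J^j$, and the Claim applies with $\nu(q)=jq-r$.

\medskip

\noindent (1) A functional of degree $-1$ kills $1$, so $1\in W_1$. Let $\xi,\xi'$ be two points of $\Gamma$. By lying over, the two evaluation maps $\bR\to V\to k$ extend to $k$-algebra homomorphisms $\epsilon,\epsilon':\bB\to k$. On the basis of Proposition~\ref{split}(1) define an $\bA$-linear map $\phi:\bB\to\bA$ by
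\[ \phi(1)=0,\qquad \phi(w)=(\epsilon(w)-\epsilon'(w))\,x_0^{\deg w-1}\quad (w\neq 1). \]
It has degree $-1$ and reduces to $\epsilon-\epsilon'$ modulo $\fo$. Restricting it to $\bR$, we see that every $v\in W_1$ takes the same value at all points of $\Gamma$. After subtracting a constant we may assume that $v$ is nilpotent. If $a$ lifts $v$, then $a^{q_0}\in\q\bR^{\circ}$ for some power $q_0$ of $p$. The Claim, with $j=1$ and $\nu(q)=q/q_0$, gives $v=0$. Hence $W_1=k\cdot1$. Finally $W_0\subset W_1$ and $\theta_0(1)=1$, so $W_0=0$.
\end{proof}

\section{Determinantal equations}

\noindent
In this section the characteristic is arbitrary unless it is specified. We fix admissible coordinates and the following data:
\begin{itemize}
\item a linear form $\ell\in\bT$;
\item forms $u_1,\ldots,u_b\in\bT$ of degrees $\delta_1,\ldots,\delta_b\geq 0$;
\item functionals $\phi_1,\ldots,\phi_b$ of degrees $-\gamma_1,\ldots,-\gamma_b$.
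\end{itemize}
Let $\bC=\bA[z]$, where $z$ is a new variable of degree one, and extend the $\phi_i$ to $\bC$-linear maps $\bR[z]\to\bC$. The $\bC$-module $E=\bR[z]\oplus\bC^b$ is finitely generated and torsion-free of rank $e+b$. Consider its endomorphism
\[ \Phi(a,v)=\Big((z-\ell)a+\sum_{i=1}^b v_iu_i,\ \big(\phi_1(a),\ldots,\phi_b(a)\big)\Big). \]
The eigenvalues of $\Phi$ over the fraction field of $\bC$ are integral over $\bC$. Since $\bC$ is normal, the characteristic polynomial of $\Phi$ has coefficients in $\bC$. In particular $\Delta=\det\Phi$ lies in $\bC$. Substituting $\ell$ for $z$ gives an element $\Delta(\ell)\in\bT$.

\begin{Theorem}\label{equations}
Let $\tau$ be an upper bound for all the $\delta_i$ and $\gamma_i$, and set
\[ \sigma=e-b+\sum_{i=1}^b\delta_i-\sum_{i=1}^b\gamma_i. \]
Then $\Delta$ is homogeneous of degree $\sigma$, and $X$ is defined in degree $\sigma+\tau+1$ at every point of $\PP^N$ where $\Delta(\ell)$ does not vanish.
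\end{Theorem}

\begin{proof}
We may assume $\Delta\neq0$. Give $E$ the two gradings
\[ E'=\bR[z][-1]\oplus\bigoplus_{i=1}^b\bC[-\delta_i],\qquad E''=\bR[z]\oplus\bigoplus_{i=1}^b\bC[-\gamma_i-1]. \]
Then $\Phi:E'\to E''$ preserves degrees. Compute $\Delta$ using $e$ homogeneous elements of $\bR$ that are linearly independent over $\bA$, together with the standard basis of $\bC^b$. We find that $\Delta$ is homogeneous of degree $e+\sum\delta_i-\sum(\gamma_i+1)=\sigma$.

By the Cayley--Hamilton theorem there is an endomorphism $\Psi$ of $E$, a polynomial in $\Phi$, such that
\[ \Phi\Psi=\Psi\Phi=\Delta\cdot\mathrm{id}_E. \]
As $\Phi$ is injective, $\Psi:E''\to E'$ is homogeneous of degree $\sigma$. Let $\beta:E''\to\bigoplus\bC[-\delta_i]$ be its second component. Make $\bT$ a $\bC$-algebra by $z\mapsto\ell$, and consider the degree-preserving $\bC$-linear map
\[ \varepsilon:\bigoplus_{i=1}^b\bC[-\delta_i]\lar\bT,\qquad \varepsilon(v)=\sum_{i=1}^b v_i(\ell)\,u_i. \]
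Setting $z=\ell$ in the first component of the identity $\Phi\Psi(a,v)=\Delta\cdot(a,v)$ gives
\begin{equation}\label{cramer}
\varepsilon\beta(a,v)=\Delta(\ell)\,a(\ell)\quad\text{in }\bR .
\end{equation}

Put $\fb=\p_{\leq\sigma+\tau+1}$. Comparing degrees in (\ref{cramer}) yields two families of equations.
\begin{enumerate}
\item[(a)] If $f\in\bT$ is a form of degree at most $\tau+1$, then $\Delta(\ell)f-\varepsilon\beta(f,0)\in\fb$. Indeed, this is a form of $\p$ of degree $\sigma+\deg f$.
\item[(b)] For all $v\in\bC^b$ we have $\varepsilon\beta(0,v)\in\fb$. Indeed, for the $i$-th standard basis vector this is a form of $\p$ of degree $\sigma+\gamma_i+1$, and the general case follows by linearity.
\end{enumerate}

Let $\mathbf D=(\bT/\fb)[1/\Delta(\ell)]$. We must show that $\p\mathbf D=0$. By (a), the $\bC[1/\Delta]$-submodule of $\mathbf D$ generated by $u_1,\ldots,u_b$ contains $1$ and the product of each $u_i$ with each variable of $\bT$. It is therefore all of $\mathbf D$. So for $f\in\p$ there are $h\geq0$ and $v\in\bC^b$ with
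\[ \Delta(\ell)^hf\equiv\varepsilon(v)\pmod{\fb}. \]
In particular $\varepsilon(v)\in\p$. This says that the polynomial $\sum v_iu_i\in\bR[z]$ vanishes at $z=\ell$, so it equals $-(z-\ell)a$ for some $a\in\bR[z]$. Then $\Phi(a,v)=(0,v')$ for some $v'\in\bC^b$. Applying $\Psi$ gives $\Delta v=\beta(0,v')$, and (b) shows that $\Delta(\ell)\varepsilon(v)\in\fb$. Hence $\Delta(\ell)^{h+1}f\in\fb$, as required.
\end{proof}

For the data coming from the sequence (\ref{sally}), the determinant is a characteristic polynomial on the Sally module. This takes care of the points outside $X$.

\begin{Corollary}\label{outside}
If $k$ has positive characteristic, then $X$ is defined in degree $e-c+1$ at every point $\xi\notin X$.
\end{Corollary}

\begin{proof}
Any $n+1$ general linear forms through $\xi$ have no common zero on $X$. So there are admissible coordinates in which $x_0,\ldots,x_n$ vanish at $\xi$. Choose $\ell$ with $\ell(\xi)\neq0$. Apply Theorem~\ref{equations} to the forms $1,y_1,\ldots,y_c$ and the functionals $\theta_0,\ldots,\theta_c$ of Proposition~\ref{split}. Here $\sigma=e-c-1$ and $\tau=1$.

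Write $\bR=\operatorname{im}\iota\oplus S$ with $S=\bigcap\ker\theta_i$, and let $\ell_S:S\to S$ be multiplication by $\ell$ followed by the projection onto $S$. With respect to the decomposition $E=(\operatorname{im}\iota)[z]\oplus S[z]\oplus\bC^{c+1}$ we have
\[ \Phi=\begin{pmatrix} *&*&1\\ *&z-\ell_S&0\\ 1&0&0\end{pmatrix},\qquad\text{so}\qquad\Delta=\pm\det(z-\ell_S). \]
Thus $\pm\Delta$ is monic in $z$ of degree $e-c-1$ and homogeneous of the same degree. Its remaining coefficients vanish at $\xi$, and $\Delta(\ell)(\xi)=\pm\ell(\xi)^{e-c-1}\neq0$.
\end{proof}

\section{Smooth points and rational singularities}

\noindent
At a singular point of $X$ we may have to add forms of higher degree to $1,y_1,\ldots,y_c$, and this raises $\sigma$. Theorem~\ref{functionals}(2) supplies functionals of low enough degree to compensate. At a smooth point one has $\n=0$ in the next proof, and no forms are added.

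\begin{Theorem}\label{charp}
Suppose that $k$ has positive characteristic. Let $\xi\in X$ be a closed point such that $\cO_{X,\xi}$ is Cohen--Macaulay and $F$-injective. Then $X$ is defined in degree $e-c+1$ at $\xi$.
\end{Theorem}

\begin{proof}
Let $x_1,\ldots,x_n$ be general linear forms vanishing at $\xi$. After dehomogenizing, they generate a reduction of the maximal ideal of $\cO_{X,\xi}$. A general hyperplane through $\xi$ contains no member of a given finite list of subvarieties different from $\{\xi\}$. Hence $\Gamma=X\cap\{x_1=\cdots=x_n=0\}$ is finite. For the same reason it meets the singular locus of $X$, which has dimension less than $n$, at most in $\xi$.

Choose $x_0$ vanishing at no point of $\Gamma$, and complete to admissible coordinates with forms $y_1,\ldots,y_c$ vanishing at $\xi$. Choose a linear form $\ell$ that vanishes at $\xi$ and at no other point of $\Gamma$. Theorem~\ref{functionals} applies, and we use its notation. Let $\tau$ be the least positive integer with $\n^{\tau+1}=0$. Then
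\begin{equation}\label{loewy}
\lambda(\n^2)\geq\tau-1.
\end{equation}

\medskip

\noindent{\em The forms.} The ring $V'=V/\ell V$ is a local quotient of $k[y_1,\ldots,y_c]$. Its maximal ideal is generated by the $y_i$ and is the image of $\n$. Let $G_j\subset V'$ be the image of the polynomials of degree at most $j$, and set $g_j=\dim V'/G_j$. We have $V'=G_j+\n^{j+1}V'$, and $\n^{j+1}V'$ is a quotient of $\n^{j+1}/\ell\n^j$. Therefore
\begin{equation}\label{gj}
g_j\leq\lambda(\n^{j+1}/\ell\n^j)\quad(j\geq1),\qquad g_j=0\quad(j\geq\tau).
\end{equation}
Let $u_1,\ldots,u_b$ consist of $1,y_1,\ldots,y_c$ and, for each $j$ with $2\leq j\leq\tau$, of $g_{j-1}-g_j$ monomials of degree $j$ in the $y_i$ giving a basis of $G_j/G_{j-1}$. Then all $\delta_i\leq\tau$, and
\begin{equation}\label{sumdelta}
b=c+1+g_1,\qquad \sum_{i=1}^b\delta_i=c+2g_1+\sum_{j=2}^{\tau}g_j .
\end{equation}
The elements $1,y_1,\ldots,y_c$ are linearly independent in $V$ by Proposition~\ref{split}(2), and the other $u_i$ are linearly independent in $V'/G_1$. So the $u_i$ span a $b$-dimensional subspace $M\subset V$, which maps onto $V'$. Set
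\[ U=\{a\in V\mid \ell a\in M\}. \]
Its dimension is
\[ \dim U=\dim(0:_V\ell)+\dim(M\cap\ell V)=\dim V'+(b-\dim V')=b. \]

\medskip

\noindent{\em The functionals.} The image of $H_j$ in $U^*$ has dimension $h_j=\dim U/(U\cap W_j)$. Theorem~\ref{functionals}(1) gives $h_0=b$ and $h_1\geq b-1$. For $j\geq2$ the space $0:_{\n^j}\ell$ lies in $U$, and it meets $W_j$ trivially by Theorem~\ref{functionals}(2). Using (\ref{gj}) we get
\[ h_j\geq\lambda(0:_{\n^j}\ell)=\lambda(\n^j/\ell\n^j)\geq\lambda(\n^j/\n^{j+1})+g_j . \]
Take a basis of the image of $H_{\tau}$ in $U^*$, and extend it successively to bases of the images of $H_{\tau-1},\ldots,H_0$. This produces functionals $\phi_1,\ldots,\phi_b$ of degrees $-\gamma_i$, with $0\leq\gamma_i\leq\tau$, such that the $\overline{\phi_i}$ restrict to a basis of $U^*$ and
\begin{equation}\label{sumgamma}
\sum_{i=1}^b\gamma_i=\sum_{j=1}^{\tau}h_j\geq c+g_1+\lambda(\n^2)+\sum_{j=2}^{\tau}g_j .
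\end{equation}

\medskip

\noindent{\em The determinant.} Form $\Phi$ and $\Delta$ from these data, and let $\mathfrak M=(\fo,z)\subset\bC$. Modulo $\mathfrak M$, the map $\Phi$ becomes the endomorphism
\[ (a,v)\longmapsto\Big(-\ell a+\sum v_iu_i,\ \big(\overline{\phi_1}(a),\ldots,\overline{\phi_b}(a)\big)\Big) \]
of $V\oplus k^b$. If $(a,v)$ is in its kernel, then $a\in U$ and all $\overline{\phi_i}(a)=0$. So $a=0$, and then $v=0$. The endomorphism is thus bijective. By Nakayama's Lemma $\Phi_{\mathfrak M}$ is surjective, hence an automorphism of $E_{\mathfrak M}$. Its inverse has determinant in the normal ring $\bC_{\mathfrak M}$, so $\Delta\notin\mathfrak M$. Since $\xi=(1:0:\cdots:0)$ and $\ell(\xi)=0$, this says that $\Delta(\ell)$ does not vanish at $\xi$.

\medskip

By Theorem~\ref{equations}, $X$ is defined in degree $\sigma+\tau+1$ at $\xi$. From (\ref{sumdelta}) and (\ref{sumgamma}) we obtain $\sigma\leq e-c-1-\lambda(\n^2)$. Together with (\ref{loewy}) this gives
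\[ \sigma+\tau+1\leq e-c+\tau-\lambda(\n^2)\leq e-c+1. \qedhere \]
\end{proof}

\subsubsection*{Reduction modulo $p$}
For rational singularities we need the theorem of Hara \cite{Hara} and Mehta--Srinivas \cite{MS}: if an affine variety in characteristic zero has rational singularities, and one takes a model of it over a finitely generated $\mathbb Z$-algebra, then the fibers over the closed points of a dense open subset of the base are $F$-rational.

\begin{Theorem}\label{main}
Let $X\subset\PP^N$ be a nondegenerate variety of degree $e$ and codimension $c$, and let $\xi$ be a closed point of $\PP^N$. Then $X$ is defined in degree $e-c+1$ at $\xi$ in each of the following cases:
\begin{enumerate}
\item[{\rm (1)}] $\xi\notin X$, or $\xi$ is a smooth point of $X$.
\item[{\rm (2)}] $k$ has characteristic zero and $X$ has a rational singularity at $\xi$.
\item[{\rm (3)}] $k$ has positive characteristic and $\cO_{X,\xi}$ is Cohen--Macaulay and $F$-injective.
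\end{enumerate}
\end{Theorem}

\begin{proof}
In positive characteristic this is Corollary~\ref{outside} and Theorem~\ref{charp}. Assume that $k$ has characteristic zero. A smooth point is a rational singularity, so it suffices to treat the case $\xi\notin X$ and case (2).

Put $m=e-c+1$, take coordinates with $\xi=(1:0:\cdots:0)$, and let $\fN\subset\bT$ be the maximal ideal of $(1,0,\ldots,0)\in k^{N+1}$. The space $\p/\fN\p$ is the fiber of $\cI_X$ at $\xi$. By Nakayama's Lemma, the assertion is that
\[ C=\p/(\p_{\leq m}+\fN\p) \]
is zero.

Choose a finitely generated $\mathbb Z$-subalgebra $D\subset k$ containing the coefficients of a set of homogeneous generators of $\p$. These define $\p_D\subset\bT_D$, and hence $\bR_D$ and $C_D$. The $D$-module $C_D$ is finitely generated. After inverting an element of $D$ we may assume that the graded components of $\bR_D$ are free over $D$. Then $\p_D$ and $C_D$ commute with base change, and all fibers of $\bR_D$ have the Hilbert function of $\bR$. We may also assume that the geometric fibers of $\bR_D$ are domains (\cite[9.7.7]{EGA}). They then define nondegenerate varieties of degree $e$ and codimension $c$.

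If $\xi\notin X$, we invert the nonzero value at $\xi$ of one of the generators of $\p_D$. In case (2) we apply the theorem of Hara and Mehta--Srinivas to an affine neighborhood of $\xi$ with rational singularities. After enlarging $D$ we may assume that the local ring at $\xi$ of every closed fiber is $F$-rational, hence Cohen--Macaulay and $F$-injective.

Let $\kappa_0$ be the residue field of a maximal ideal of $D$. It is a finite field; let $\kappa$ be its algebraic closure. In case (2), both properties of the local ring persist over $\kappa$. For $F$-injectivity this is because the top local cohomology is tensored with $\kappa$, and Frobenius takes a $\kappa_0$-basis of $\kappa$ to a $\kappa_0$-basis. The result in positive characteristic now gives $C_D\otimes_D\kappa=0$. By Nakayama's Lemma $C_D$ is a torsion $D$-module, so $C=C_D\otimes_Dk=0$.
\end{proof}

\subsubsection*{Consequences and examples}
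The first assertion below is the answer to Noma's question. The second is the subject of the other problem studied in \cite{Noma10}.

\begin{Corollary}\label{global}
Let $X\subset\PP^N$ be a nondegenerate variety of degree $e$ and codimension $c$.
\begin{enumerate}
\item[{\rm (1)}] If $X$ is smooth, or if $k$ has characteristic zero and $X$ has rational singularities, then $\cI_X(e-c+1)$ is generated by its global sections.
\item[{\rm (2)}] With no hypothesis on the singularities, a line $L\not\subset X$ meets $X$ in a scheme of length at most $e-c+1$.
\end{enumerate}
\end{Corollary}

\begin{proof}
Assertion (1) is Theorem~\ref{main} applied at every closed point. For (2), choose $\xi\in L\setminus X$ and a form $f\in\p$ of degree at most $e-c+1$ with $f(\xi)\neq0$. Then $X\cap L$ is a subscheme of the divisor of $f$ on $L$.
\end{proof}

For smooth varieties the next bound is due to Bertram--Ein--Lazarsfeld \cite{BEL} and Noma \cite{Noma18}.

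\begin{Corollary}
Suppose that $k$ has characteristic zero and that $X$ is locally a complete intersection with rational singularities. Then $\cI_X$ is $(c(e-c)+1)$-regular.
\end{Corollary}

\begin{proof}
If such a variety is cut out as a scheme by forms of degree at most $m$, then $\cI_X$ is $(c(m-1)+1)$-regular (\cite{CU}, \cite{dFE}). By Corollary~\ref{global}(1) we may take $m=e-c+1$.
\end{proof}

\begin{Example}\label{sharp}{\rm
Let $c\geq2$ and $e\geq c+1$. Let $X\subset\PP^{c+1}$ be the closure of the curve
\[ t\longmapsto(1:t:\cdots:t^{c-1}:t^{e-1}:t^e). \]
It is smooth and nondegenerate, of degree $e$ and codimension $c$. The line $L$ on which the first $c$ coordinates vanish meets $X$ at $t=\infty$ with length $e-c+1$. So every hypersurface of degree at most $e-c$ that contains $X$ also contains $L$, and the degree in Theorem~\ref{main} cannot be lowered. Curves with such secant lines are the extremal curves of \cite{GLP}.
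}\end{Example}

\begin{Example}\label{cone}{\rm
By \cite{MP} there is a nondegenerate variety $Y$ whose ideal has a minimal generator of degree greater than $e=\deg Y$. Let $X$ be the projective cone over $Y$, with vertex $\xi$. It has the same degree and codimension as $Y$. The ideal of $X$ in $\cO_{\PP^N,\xi}$ is the localization of the ideal of $Y$ at the irrelevant ideal, so $X$ is not defined in degree $e$ at $\xi$. Noma's question therefore has a negative answer for arbitrary singular varieties. By Theorem~\ref{main}(1) the failure is always due to embedded components supported in the singular locus.
}\end{Example}

\begin{Remark}{\rm
Theorem~\ref{main} concerns the ideal sheaf of $X$. It does not bound the degrees of the minimal generators of $\p$, and it does not prove the regularity conjecture for smooth varieties. We also do not know whether its conclusion holds at every Cohen--Macaulay point. The only use of $F$-injectivity is the implication (\ref{Fclosed}) in the proof of Theorem~\ref{functionals}.
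}\end{Remark}

\end{document}
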